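\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{pro}[lemma]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BA}{\mathbf{BA}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bmm}{\mathbf{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Schmidt's Game on Convex Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Diophantine approximation on the boundary $K$ of a convex body in $\R^N$, assuming no smoothness. If the modulus of convexity is of power type $p<N+1$, then
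\[
\dim K\cap\bigcap_{i=1}^\infty\Lambda_i\big(\BA(w^{(i)})\big)=\dim K
\]
for all non-singular affine maps $\Lambda_i$ and all weights $w^{(i)}$, where $\BA(w)$ is the set of weighted badly approximable vectors. Moreover, $K$ is strongly extremal and satisfies Khintchine's theorem. The threshold $N+1$ is sharp: for each $p>N+1$ there is such a body with no badly approximable boundary point at all. We also find the threshold for each individual weight.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $N\ge2$. A \emph{weight} is a vector $w\in\R^N$ with positive entries of sum $1$; its least entry is denoted by $w_{\min}$. The set of $w$-badly approximable vectors is
\[
\BA(w)=\Big\{y\in\R^N:\ \inf_{q\ge1}\ q\max_i\|qy_i\|^{1/w_i}>0\Big\},
\]
where $\|\cdot\|$ is the distance to $\Z$. Equal weights give the usual set $\BA$.

By playing Schmidt's game \cite{S} on the support of an absolutely friendly measure, Fishman \cite{F} showed that countably many affine images of $\BA$ meet in a subset of full dimension of any irreducible self-similar set with the open set condition. Hypersurfaces are out of reach of that method, since they look like hyperplanes at small scales. For them the corresponding question goes back to Davenport. It was answered for $C^2$ non-degenerate planar curves by Badziahin and Velani \cite{BV}, and for analytic non-degenerate manifolds by Beresnevich \cite{B}. The winning property was obtained for curves in \cite{ABV,BNY2}, and recently for analytic manifolds by Datta and Shao \cite{DS}. Non-degenerate manifolds are also strongly extremal \cite{KM} and satisfy Khintchine's theorem \cite{BDV,BY,BDY}.

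Non-degeneracy is a condition on derivatives of order two or more. For Khintchine's theorem in the plane it was relaxed in \cite{BZ,H}, which treat limits of curves whose curvature lies between two positive constants. Problem 2 of \cite{B} asks in general for sufficient, and if possible necessary, conditions for the full dimension statement. This suggests two questions about the boundary $K$ of a convex body.
\begin{enumerate}
\item Can convexity replace smoothness altogether in these theorems?
\item If so, how convex must $K$ be?
\end{enumerate}

\begin{defn}
Let $\Omega\subset\R^N$ be a convex body and $p\ge2$. Call $K=\partial\Omega$ \textbf{$p$-convex} if there is $c>0$ such that $B\big(\frac{y+z}2,c|y-z|^p\big)\subset\Omega$ for all $y,z\in\Omega$.
\end{defn}

For the unit sphere of a norm this says that the modulus of convexity is of power type $p$. A $p$-convex hypersurface may have a dense set of corners, and if $p>2$ its curvature may vanish almost everywhere. For a non-increasing function $\varphi>0$, let $W(w,\varphi)$ be the set of $y$ for which the system $\|qy_i\|<\varphi(q)^{w_i}$, $1\le i\le N$, has infinitely many solutions $q\ge1$.

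\begin{main}
Let $K\subset\R^N$ be $p$-convex with $p<N+1$.
\begin{enumerate}
\item For all non-singular affine maps $\Lambda_i$ and all weights $w^{(i)}$,
\[
\dim K\cap\bigcap_{i=1}^\infty\Lambda_i\big(\BA(w^{(i)})\big)=N-1.
\]
\item $K$ is strongly extremal.
\item $K\cap W(w,\varphi)$ has zero or full surface measure according as $\sum\varphi(q)$ converges or diverges.
\end{enumerate}
For every $p>N+1$ there is a norm on $\R^N$ whose unit sphere is $p$-convex and consists entirely of very well approximable points. All three statements fail for it.
\end{main}

For a single weight $w$ we show that the threshold for meeting $\BA(w)$ is $p=1+1/w_{\min}$. Statement 2 also holds at $p=N+1$. We do not decide statements 1 and 3 at that endpoint.

\medskip

In section 1 we introduce a property of lattices which passes from one scale to the next on the support of an absolutely friendly measure.

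In section 2 we prove a winning theorem for an arbitrary Lipschitz map: the game can be lost only at points where the map has no good tangent, or where the tangent violates a Diophantine condition. Reducing to fractal measures, and using an auxiliary diagonal action there, are ideas of Beresnevich, Nesharim and Yang \cite{BNY1,BNY2}.

On a smooth manifold such Diophantine conditions are checked by applying quantitative non-divergence to the manifold itself. That tool is not available here. Section 3 replaces it by a count of the rational hyperplanes which nearly support a convex hypersurface.

In section 4 we deduce that the exceptional points have dimension less than $N-1$, uniformly in the weight.

Section 5 contains the three positive statements, and section 6 the counterexample.

\subsection*{Notation}

We put $d=N-1$. Balls are closed, $|\cdot|$ is the Euclidean norm, $\vol$ is Lebesgue measure, $\cov$ is the covolume of a lattice in its span, and $\dim$ is Hausdorff dimension. The letter $T$ always denotes a power of $2$. In the proofs we permute coordinates so that $w_1\ge\dots\ge w_N$.

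For $a=(a_0,\ba)\in\Z\times\Z^N$ let $L_a(y)=a_0+\ba\cdot y$. By Mahler's transference theorem and the Dani correspondence (see \cite{K,B}), $y\in\BA(w)$ if and only if for some $T_0$
\begin{equation}\label{dani}
\inf_{T\ge T_0}\ \inf_{a\ne0}\ \max\big(T|L_a(y)|,\,T^{-w_1}|a_1|,\dots,T^{-w_N}|a_N|\big)>0.
\end{equation}

A \emph{chart} of $K=\partial\Omega$ is a map $\Phi:U\to K$, $\Phi(x)=A(x,f(x))$. Here $U\subset\R^d$ is an open cube, $f$ is convex and Lipschitz, $A$ is a non-singular affine map, and $A^{-1}\Omega$ lies above the graph of $f$. Charts are bi-Lipschitz, and finitely many cover $K$. If $K$ is $p$-convex, then for some $c>0$
\begin{equation}\label{pconv}
f(x)+f(x')-2f\Big(\frac{x+x'}2\Big)\ge c|x-x'|^p\qquad(x,x'\in U).
\end{equation}
The property of being $p$-convex survives non-singular affine maps and increasing $p$.

\section{Friendly measures and good lattices}

In this section and the next, $\mu$ is an absolutely friendly measure on $\R^d$ with a power law. That is, there are $\delta_1,\delta_2>0$ such that all small balls $B=B(x,r)$ centered in $\supp\mu$ satisfy $\mu(B)\asymp r^{\delta_1}$, and the part of $B$ within $\eta r$ of any hyperplane has measure $\ll\eta^{\delta_2}\mu(B)$. We need the following case of \cite[Theorem 4.3]{KLW}.

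\begin{pro}\label{KLW}
There are $C,\alpha,r_0>0$, depending on $\mu$ and $N$, with the following property. Let $B$ be a ball of radius at most $r_0$ centered in $\supp\mu$. Let $h:\R^d\to SL_{N+1}(\R)$ be a map all of whose minors are affine functions. Suppose that $\sup_{x\in B}\cov(h(x)\Delta)\ge1$ for every non-zero primitive sublattice $\Delta\subset\Z^{N+1}$. Then for all $\eta>0$
\[
\mu\{x\in B:\ h(x)\Z^{N+1}\text{ has a non-zero vector shorter than }\eta\}\le C\eta^\alpha\mu(B).
\]
\end{pro}

The hypotheses of \cite{KLW} hold because decay near hyperplanes gives $\mu\{x\in B:|F(x)|<\eta\sup_B|F|\}\ll\eta^{\delta_2}\mu(B)$ for every affine vector valued $F$. In particular the suprema of $|F|$ over $B$ and over $B\cap\supp\mu$ are comparable.

Write $z=(z_0,\dots,z_N)$ for points of $\R^{N+1}$, and let $u_sz=z+sz_1e_0$. Fix $0<\tau\le1/(2N)$.

\begin{defn}
Let $S\ge1$. A unimodular lattice $\Gamma\subset\R^{N+1}$, with dual $\Gamma^*$, is \textbf{$S$-good} if
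\begin{itemize}
\item[(i)] every non-zero $z\in\Gamma$ with $|z|\le S^\tau$ has $|z_1|>1/S$;
\item[(ii)] every non-zero $z\in\Gamma^*$ with $|z|\le S^\tau$ has $|z_0|>1/S$.
\end{itemize}
\end{defn}

\begin{lemma}\label{expand}
There is $c=c(N)>0$ such that if $S$ is large and $\Gamma$ is $S$-good, then every primitive $\Delta\subset\Gamma$ of rank $1\le k\le N$ satisfies
\[
\max(\cov\Delta,\ \cov u_s\Delta)\ge cS^\tau,\qquad s=S^{N+3}.
\]
\end{lemma}

\begin{proof}
Suppose not. Let $V$ be the span of $\Delta$, let $\alpha_1$ be the norm of the functional $z_1$ on $V$, and let $\alpha_0$ be the distance from $e_0$ to $V$. If $\zeta$ is the exterior product of a basis of $\Delta$, then $u_s\zeta=\zeta+s\zeta'$ with $|\zeta'|\le2cS^{\tau-N-3}$. Take an orthonormal basis $f_1,\dots,f_k$ of $V$ with $z_1$ vanishing on $f_2,\dots,f_k$. Then
\[
|\zeta'|=\alpha_1|\zeta|\,|e_0\wedge f_2\wedge\dots\wedge f_k|\ge\alpha_0\alpha_1|\zeta|.
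\]
By Minkowski's theorem $\Delta$ contains $z\ne0$ with $|z|\ll|\zeta|^{1/k}$, so $|z|\le S^\tau$ if $c$ is small. Now (i) gives $\alpha_1>S^{-1-\tau}$ and $|\zeta|\gg S^{-N}$. The lattice $\Gamma^*\cap V^\perp$ also has covolume $|\zeta|$, and its vectors satisfy $|z_0|\le\alpha_0|z|$. So in the same way (ii) gives $\alpha_0>S^{-1-\tau}$. Hence $|\zeta'|\gg S^{-N-2-2\tau}$. As $\tau\le1/4$, this is a contradiction for large $S$.
\end{proof}

For $y,v\in\R^N$ with $v_1=1$ consider the unimodular lattice
\[
\Gamma_T(y,v)=\big\{\big(TL_a(y),\,T^{-w_1}\ba\cdot v,\,T^{-w_2}a_2,\dots,T^{-w_N}a_N\big):\ a\in\Z^{N+1}\big\}.
\]
Since $w_1$ is the largest weight, for bounded $v$ the length of this vector is comparable to the maximum in \eqref{dani}. The dual lattice consists of the vectors
\begin{equation}\label{dual}
\big(q/T,\ T^{w_1}r_1,\ T^{w_2}(r_2-r_1v_2),\dots,T^{w_N}(r_N-r_1v_N)\big),
\end{equation}
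where $r=\bmm-qy$ and $(q,\bmm)\in\Z\times\Z^N$. Indeed, the scalar product of the two vectors is $qa_0+\bmm\cdot\ba$. Put
\[
\rho_T=T^{-1-w_1}.
\]
Replacing $y$ by $y+s\rho_Tv$ applies $u_s$ to each vector of $\Gamma_T(y,v)$.

\begin{lemma}\label{inherit}
Let $\Psi:\R^d\to\R^N$ be affine, let $v=D\Psi\,u$ have $v_1=1$, and put $\Gamma(x)=\Gamma_T(\Psi(x),v)$. Let $B$ be a ball as in Proposition \ref{KLW} which contains $x_1$ and $x_1+S^{N+3}\rho_Tu$. Suppose that $\Gamma(x_1)$ is $S$-good, with $S$ large in terms of $N$ and $\tau$. Put $S'=S^{\tau/(2N)}$.
\begin{enumerate}
\item Let $g$ be diagonal, of determinant $1$, with entries at least $1/S'$. The set of $x\in B$ for which $g\Gamma(x)$ or $g\Gamma(x)^*$ has a non-zero vector shorter than $\eta$ has measure at most $2C\eta^\alpha\mu(B)$.
\item $\mu\{x\in B:\Gamma(x)\text{ is not }S'\text{-good}\}\ll(S')^{-\alpha/(2N+2)}\mu(B)$.
\end{enumerate}
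\end{lemma}

\begin{proof}
Only one row of the matrix defining $\Gamma(x)$ depends on $x$. So its minors are affine, and so are those of its inverse transpose. The matrix $g$ multiplies the covolume of a sublattice of rank at most $N$ by at least $S^{-\tau/2}$. Thus Lemma \ref{expand} gives the hypothesis of Proposition \ref{KLW} for $g\Gamma(x)$. It also gives it for $g\Gamma(x)^*$, since a primitive sublattice of $\Gamma(x)^*$ has the same covolume as its annihilator in $\Gamma(x)$. This proves 1.

For 2 take $g=t\diag(S'^{-\tau},S',S'^{-\tau},\dots,S'^{-\tau})$, where
\[
t=S'^{-(1-N\tau)/(N+1)}\le S'^{-1/(2N+2)}.
\]
A vector violating (i) has $|gz|<2t$. For (ii) interchange the first two entries of $g$.
\end{proof}

\section{The game for Lipschitz maps}

We use hyperplane absolute winning (HAW) sets \cite{BFKRW} through the following facts only.

\begin{pro}\label{HAW}
\begin{enumerate}
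\item Countable intersections of HAW sets are HAW \cite{BFKRW}.
\item An HAW set is winning for Schmidt's game on $\supp\mu$ \cite{BFKRW}, and so meets $\supp\mu$ in a set of full dimension \cite[Theorems 3.1 and 5.1]{F}.
\item A Borel subset of $\R^d$ is HAW if it meets the support of every compactly supported absolutely friendly measure with a power law \cite[\S2]{BNY1}.
\end{enumerate}
\end{pro}

A subset of an open cube $U$ is called HAW on $U$ if its union with $\R^d\setminus U$ is HAW. From now on
\[
\sigma=\frac1{10N},\qquad\text{so that}\qquad\sigma(N+3)\le\frac14.
\]

\begin{defn}
Let $\Phi:U\to\R^N$ be Lipschitz, let $w$ be a weight and let $C\ge2N$. A point $x\in U$ is \textbf{$C$-regular} if $\Phi$ is differentiable at $x$ and
\begin{itemize}
\item[(R1)] $|\Phi(x')-\Phi(x)-D\Phi(x)(x'-x)|\le C|x'-x|^{3/2}$ for all $x'\in U$;
\item[(R2)] there is $v=D\Phi(x)u$ with $|u|\le C$ and $v_1=1$ such that $\Gamma_T(\Phi(x),v)$ is $T^\sigma$-good, with $\tau=1/C$, for all $T\ge C$.
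\end{itemize}
It is \textbf{regular} if it is $C$-regular for some $C$.
\end{defn}

\begin{theorem}\label{game}
If a Borel set $E\subset U$ contains all non-regular points, then $\Phi^{-1}(\BA(w))\cup E$ is HAW on $U$.
\end{theorem}

\begin{proof}
By Proposition \ref{HAW}(3), it suffices to find a point of $\Phi^{-1}(\BA(w))$ in $Z=\supp\mu$ when $Z$ is a compact subset of $U\setminus E$.

By \cite[Theorem 2.1]{KRS} there are nested finite Borel partitions of $Z$ whose cells of level $n$ have diameter at most $3\cdot4^{-n}$ and contain a ball of $Z$ of radius $\gg4^{-n}$. By Baire's theorem there are an integer $C$ and a small cell $Q_*$, of level $n_*$, such that every cell inside $Q_*$ contains a $C$-regular point. Put $\tau=1/C$ and $\nu=\tau/(2N)$.

Let $S_*$ be a large number, to be chosen. For each $T$ define $S_j$ and integers $n_j=n_j(T)$ by
\[
S_j=T^{\sigma\nu^j},\qquad4^{-n_j}\le S_j^{N+3}\rho_T<4^{1-n_j}\qquad(0\le j\le J),
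\]
where $J=J(T)$ is the last index with $S_J\ge S_*$. We consider $T\ge T_0$, where $T_0$ is so large that $T\ge C$, $T^\sigma\ge S_*$ and $n_0(T)>n_*$.

In each cell $Q\subset Q_*$ of level $n_0(T)$ choose a $C$-regular point. Let $\Psi$ be the tangent affine map there, and let $v$ be the vector in (R2). For $x\in Q$ put $\Gamma_T(x)=\Gamma_T(\Psi(x),v)$. By (R1),
\begin{equation}\label{lin}
|\Phi(x)-\Psi(x)|\ll(T^{1/4}\rho_T)^{3/2}\le T^{-1/8}\rho_T\qquad(x\in Q).
\end{equation}
Call a cell of level $n_j(T)$ \emph{$(T,j)$-good} if it contains a point $x$ with $\Gamma_T(x)$ $S_j$-good. All cells of level $n_0(T)$ in $Q_*$ are $(T,0)$-good.

Let $Q$ be $(T,j-1)$-good and put $m=n_j-n_{j-1}$, so that $4^m\asymp S_j^{(N+3)(1/\nu-1)}$. Apply Lemma \ref{inherit}(2) to the ball of radius $4C\cdot4^{-n_{j-1}}$ about the point which makes $Q$ good. It shows that the cells in $Q$ which are not $(T,j)$-good have total measure $\ll4^{-\gamma m}\mu(Q)$. Here $\gamma>0$ and the implied constant do not depend on $S_*$, $T$ or $j$. Also $m\ge m_*$, where $m_*\to\infty$ as $S_*\to\infty$.

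Let $Z_n=Q_*$ for $n\le n_*$. For $n>n_*$ obtain $Z_n$ from $Z_{n-1}$ by deleting, for each pair $(T,j)$ with $n_j(T)=n$, the cells which are not $(T,j)$-good. The numbers $n$ and $m$ determine $S_j$, and then $\rho_T$, up to bounded factors. So they arise from boundedly many pairs $(T,j)$. Therefore
\[
\mu(Z_n)\ge\mu(Z_{n-1})-C_1\sum_{m\ge m_*}4^{-\gamma m}\mu(Z_{n-m}).
\]
Choose $S_*$ so that $m_*\ge1$ and $C_1\sum_{m\ge m_*}2^{-\gamma m}\le1-2^{-\gamma}$. Induction gives $\mu(Z_n)\ge2^{-\gamma}\mu(Z_{n-1})$ for all $n$. Hence there is a point $x\in\bigcap_n\overline{Z_n}$. Put $y=\Phi(x)$.

For each $T\ge T_0$ the point $x$ lies in the closure of a $(T,J)$-good cell, and $S_J<S_*^{1/\nu}$. By \eqref{lin} there are therefore $y'$ with $|y-y'|\ll\rho_T$ and a bounded $v$ such that all non-zero vectors of $\Gamma_T(y',v)$ have length at least $S_*^{-1/\nu}$. Since $T|L_a(y)-L_a(y')|\ll T^{-w_1}|\ba|$, condition \eqref{dani} holds for $y$.
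\end{proof}

\section{A convex simplex lemma}

In this section and the next, $f$ is a convex Lipschitz function on an open cube $U\subset\R^d$, and $X\subset U$ is a compact cube. Choose measurably a subgradient $\xi(x)$ at each point. With $\ba=(\ba',a_N)$ write
\[
L_a(x)=a_0+\ba'\cdot x+a_Nf(x),\qquad\nabla L_a(x)=\ba'+a_N\xi(x).
\]
Let $\epsilon>0$ be small and $T$ large. We write $A\lesssim B$ for $A\ll T^{O(\epsilon)}B$. The constant in the exponent depends only on $N$ and, later, on $p$. The constant in $\ll$ may depend on $f$, $X$ and $\epsilon$ as well. Put $\beta_T=T^{-3N-1}$, and let $r_1$ be half the distance from $X$ to $\partial U$.

\begin{defn}
Let $X_T$ be the set of $x\in X$ such that
\begin{itemize}
\item[(T1)] $D_r(x):=\sum_{i=1}^d\big(f(x+re_i)+f(x-re_i)-2f(x)\big)\le T^\epsilon r^2$ for all dyadic $r\in[T^{-3},r_1]$;
\item[(T2)] $\max(1,|\bb|)^d\,|b_0+\bb\cdot x|\ge T^{-\epsilon}$ for all non-zero $(b_0,\bb)\in\Z\times\Z^d$ with $|\bb|\le T^3$.
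\end{itemize}
\end{defn}

\begin{lemma}\label{typical}
\begin{enumerate}
\item The $\beta_T$-neighborhood of $X\setminus X_T$ has volume $\ll T^{-\epsilon}\log T$.
\item If $x\in X_T$, $x'\in U$ and $r=\max(|x'-x|,T^{-3})$, then
\[
0\le f(x')-f(x)-\xi(x)\cdot(x'-x)\ll T^\epsilon r^2,\qquad|\xi(x')-\xi(x)|\ll T^\epsilon r.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D_r\ge0$. The integral of $D_r$ over a cube slightly larger than $X$ reduces to boundary terms, which are $O(r^2)$ because $f$ is Lipschitz. Within $\beta_T$ of a point where (T1) fails for $r$, we have $D_r>T^\epsilon r^2/2$. So each $r$ contributes volume $O(T^{-\epsilon})$. Each $\bb\ne0$ in (T2) contributes $O(T^{-\epsilon}|\bb|^{-d}+|\bb|\beta_T)$. Summing gives 1.

The function $F(x')=f(x')-f(x)-\xi(x)\cdot(x'-x)$ is convex and non-negative, and $F(x\pm re_i)\le D_r(x)$. Hence $F\le D_r(x)$ on $B(x,r/\sqrt d)$. This gives the first estimate in 2 for small $r$. The second follows from $r(\xi(x')-\xi(x))\cdot e\le F(x'+re)$ for unit vectors $e$. For $r\gg1$ both are trivial.
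\end{proof}

The next lemma is a projective form of Andrews' theorem \cite{A}.

\begin{lemma}\label{vertices}
A polytope in a fixed bounded subset of $\R^N$, each of whose vertices is a rational point with a common denominator at most $H$, has $\ll H^{N-1}$ vertices.
\end{lemma}

\begin{proof}
After an injective coordinate projection we may assume that the polytope has full dimension in $\R^k$. We may also assume $k\ge2$. Reisner, Sch\"utt and Werner \cite{RSW} proved that if the number $n$ of vertices is large in terms of $k$, then some vertex can be dropped so that the convex hull loses only a proportion $O_k(n^{-(k+1)/(k-1)})$ of its volume. The lost part contains the interior of a simplex spanned by $k+1$ of the vertices. By the determinant formula that simplex has volume at least $H^{-k-1}/k!$. Hence $n\ll H^{k-1}$.
\end{proof}

Let $\mathcal F(H,h)$ be the set of affine functions $\ell(x)=-(a_0+\ba'\cdot x)/a_N$, with $a\in\Z^{N+1}$ and $1\le a_N\le H$, such that
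\[
\ell\le f+h\ \text{ on }U,\qquad\ell(x_\ell)\ge f(x_\ell)-h\ \text{ for some }x_\ell\in X_T.
\]

\begin{theorem}\label{count}
For $1\le H\le T$ and $T^{-6}\le h\le1$,
\[
\#\mathcal F(H,h)\lesssim H^{N-1}+H^{N+1}h^{2/(N+1)}.
\]
\end{theorem}

\begin{proof}
The members of $\mathcal F=\mathcal F(H,h)$ have bounded coefficients. So there are $O(H^N)$ choices of $\ba$. For each there are $O(1+Hh)$ choices of $a_0$, because $|\sup_U(\ell-f)|\le h$. This proves the theorem when $h\ge h_*:=H^{-(N+1)/2}$. Assume $h<h_*$.

We claim that for each $x\in X_T$ at most $n$ members of $\mathcal F$ satisfy $\ell(x)\ge f(x)-h$, where
\begin{equation}\label{mult}
1\le n\lesssim1+H^2h^{2/(N+1)}.
\end{equation}
For such an $\ell$, apply Lemma \ref{typical}(2) at distance $\min(\sqrt h,r_1)$ from $x$. It gives $|\nabla\ell-\xi(x)|\le g$, where $g=C_2T^\epsilon\sqrt h\ge h$. Thus $a$ lies in the symmetric convex body
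\[
\mathcal C=\{a\in\R^{N+1}:\ |a_N|\le H,\ |L_a(x)|\le Hh,\ |\nabla L_a(x)|\le Hg\},
\]
whose volume is $\lesssim H^{N+1}h^{(N+1)/2}$. Let $\lambda_1\le\dots\le\lambda_k$ be those successive minima of $\mathcal C$ which are at most $1$. If $k\le1$ there is at most one function $\ell$. In general the number $M$ of integer points in $\mathcal C$ is $\ll(\lambda_1\cdots\lambda_k)^{-1}$. If $k=N+1$ this is $\ll\vol\mathcal C$ by Minkowski's second theorem.

Suppose $2\le k\le N$. Take independent integer vectors $a\in\lambda_1\mathcal C$ and $\tilde a\in\lambda_2\mathcal C$. If $a_N=0$, then $\max(1,|\ba'|)\le\lambda_1Hg$, and (T2) gives $(\lambda_1H)^Ng^dh\ge T^{-\epsilon}$. So $M\ll\lambda_1^{-N}\lesssim H^Nh^{(N+1)/2}$. If $a_N\ne0$, then $b=\tilde a_Na-a_N\tilde a$ is non-zero, $b_N=0$, and
\[
|\nabla L_b(x)|\le2\lambda_1\lambda_2H^2g,\qquad|L_b(x)|\le2\lambda_1\lambda_2H^2h.
\]
Now (T2) gives $(2\lambda_1\lambda_2H^2)^Ng^dh\ge T^{-\epsilon}$, and so $M\ll(\lambda_1\lambda_2)^{-N/2}\lesssim H^Nh^{(N+1)/4}$.

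Thus we may take $n\lesssim1+H^{N+1}h^{(N+1)/2}+H^Nh^{(N+1)/4}$. At $h=h_*$ the last two terms are $H^{1-(N-1)^2/4}$ and $H^{1-(N-3)^2/8}$. Both are at most $H=H^2h_*^{2/(N+1)}$. Their exponents of $h$ exceed $2/(N+1)$, so \eqref{mult} follows for all $h<h_*$.

We finish by random sampling, in the manner of Clarkson and Shor \cite{CS}. Select each member of $\mathcal F$ independently with probability $1/(2n)$. By the claim, with probability at least $1/(4n)$ a given $\ell$ is selected and is strictly larger at $x_\ell$ than every other selected function. Its coefficient vector is then a vertex of the convex hull of the selected coefficient vectors. Lemma \ref{vertices} gives $\#\mathcal F/(4n)\ll H^{N-1}$.
\end{proof}

\section{Hausdorff dimension of the exceptional set}

Assume now that $f$ satisfies \eqref{pconv}, with $p\ge N$. Fix $0<\gamma<1$, put
\[
\theta=\gamma/2,\qquad\kappa_0=\gamma^2/(8p),
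\]
and take $\epsilon$ small in terms of $N$, $p$ and $\gamma$ only. Let $X_T^+$ be the $\beta_T$-neighborhood of $X_T$. A vector $a$ with $\ba\ne0$ is \emph{tangential} at $x$ if $|\nabla L_a(x)|<T^{-\theta}|\ba|$, and \emph{transversal} otherwise.

\begin{lemma}\label{trans}
Fix $\ba\ne0$ and $\psi\le1$. Let $Q$ be either $U$ or a subcube of side $r\ge1/|\ba|$. The set of $x\in Q$ where $|L_a(x)|\le\psi$ for some $a_0$ and $a$ is transversal has volume $\ll\psi T^\theta\vol Q$.
\end{lemma}

\begin{proof}
Let $r$ be the side of $Q$. There are $O(|\ba|r)$ relevant values of $a_0$. At almost every point of the set, $|\partial_iL_a|\gg T^{-\theta}|\ba|$ for some $i$. On a line parallel to $e_i$ the function $L_a$ is convex or concave. So the points of the line with this property and with $|L_a|\le\psi$ have length $\ll\psi T^\theta/|\ba|$. Apply Fubini's theorem.
\end{proof}

\begin{lemma}\label{tang}
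Let $1\le A\le T$ and $\psi\ge T^{-2}$ satisfy $A^N\psi\lesssim1$ and $A^{p-1}\psi\lesssim T^{-\gamma}$. The set of $x\in X_T^+$ at which some tangential $a$ has $|a_N|\le A$ and $|L_a(x)|\le\psi$ has volume $\lesssim T^{-\kappa_0}$.
\end{lemma}

\begin{proof}
A tangential vector has $|\ba|\ll|a_N|$. We may assume $H/2<a_N\le H$, where $H=2^{-j}A\ge1$. Put $\delta=2\psi/H$, so that $T^{-3}\le\delta\lesssim T^{-\gamma}$. Write $G=L_a/a_N=f-\ell$. This convex function has $|G(x)|\le\delta$, and it has a subgradient of size $O(T^{-\theta})$ at $x$. Let $h$ be the least of $2\delta,4\delta,\dots$ such that $G\ge-h$ on $U$. Then $h\ll\delta+T^{-\theta}$. Moreover $\ell\in\mathcal F(H,h)$, since $G\le2\delta$ at a point of $X_T$ near $x$.

By \eqref{pconv} the convex set $\{G\le\delta\}$ has diameter $O(h^{1/p})$. If $h>2\delta$, let $-h_0$ be the minimum of $G$ on $\overline U$, so that $h_0>h/2$. The homothety of ratio $(h_0-\delta)/(h_0+\delta)$ about the minimum point maps $\{G\le\delta\}$ into $\{G\le-\delta\}$. Level sets of $G$ are null. So for every $h$
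\[
\vol\{|G|\le\delta\}\ll(\delta/h)\,h^{d/p}.
\]
By Theorem \ref{count}, the total contribution of a pair $(H,h)$ is $\lesssim\Theta(h)$, where
\[
\Theta(h)=\delta h^{d/p-1}\big(H^d+H^{N+1}h^{2/(N+1)}\big).
\]
The hypotheses give $H^{N+1}\delta\lesssim1$ and $H^p\delta\lesssim T^{-\gamma}$. Hence $\Theta(1)\lesssim1$ and
\[
\Theta(\delta)=(H^p\delta)^{d/p}\big(1+(H^{N+1}\delta)^{2/(N+1)}\big)\lesssim T^{-\gamma/p}.
\]
For large $T$ we have $h=\delta^s$ with $\theta/4\le s\le1$. Since $\log\Theta$ is a convex function of $\log h$, we get $\Theta(h)\lesssim T^{-\gamma\theta/(4p)}=T^{-\kappa_0}$. Finally, there are $O(\log^2T)$ pairs $(H,h)$.
\end{proof}

\begin{cor}\label{box}
Let $T\ge A_1\ge\dots\ge A_N>0$ and $\psi\ge T^{-2}$. Suppose that $\psi\prod_i\max(1,A_i)\lesssim T^{-\gamma}$, and that either $A_N<1$ or $A_N^{p-1}\psi\lesssim T^{-\gamma}$. Then the set of $x\in X_T^+$ for which some $a\ne0$ has $|L_a(x)|\le\psi$ and $|a_i|\le A_i$ for $1\le i\le N$ has volume $\lesssim T^{-\kappa_0}$.
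\end{cor}

\begin{proof}
By Lemma \ref{trans}, transversal vectors contribute $\lesssim T^{\theta-\gamma}$. There are no tangential vectors if $A_N<1$. Otherwise Lemma \ref{tang} applies to them.
\end{proof}

\begin{theorem}\label{exceptional}
Let $0<\omega\le1/N$ and $(p-1)\omega<1$. There is $\kappa=\kappa(N,p,\omega)>0$ with the following property. For every weight with $w_N\le\omega$, all $x\in X$ outside a set of dimension at most $d-\kappa$ are regular for the map $x\mapsto(x,f(x))$, with $u=e_1$.
\end{theorem}

\begin{proof}
Take $\gamma=\min(\sigma/N,\,1-(p-1)\omega)$, and write $y=(x,f(x))$. Let $E_T$ consist of $X\setminus X_T$ together with those $x\in X_T$ for which one of the following holds:
\begin{itemize}
\item[(I)] some $a\ne0$ has $|L_a(x)|\le T^{-1+\epsilon}$, $|a_i|\le T^{w_i+\epsilon}$ for $1\le i\le N$, and $|a_1+a_N\xi_1(x)|\le T^{w_1-\sigma}$;
\item[(II)] some $(q,\bmm)$ has $1\le q\le T^{1-\sigma}$ and $|qy_i-m_i|\le T^{-w_i+\epsilon}$ for all $i$.
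\end{itemize}
We claim that the $\beta_T$-neighborhood of $E_T$ has volume $\ll T^{-\epsilon/2}$. By Lemma \ref{typical}(1) and the choice of $\epsilon$, it is enough to get the bound $\lesssim T^{-\kappa_0}$ in cases (I) and (II). Let $|x'-x|\le\beta_T$.

\emph{Case (I).} Here $|L_a(x')|\le\psi:=2T^{-1+\epsilon}$. If $a$ is tangential at $x'$, apply Lemma \ref{tang} with $A=T^{w_N+\epsilon}$. Transversal vectors with $|\ba|<T^{2\sigma}$ contribute $\ll T^{2\sigma N+\theta}\psi\ll T^{-1/2}$ by Lemma \ref{trans}.

For the other transversal vectors use a grid of cubes $Q$ of side $T^{-2\sigma}$. By Lemma \ref{typical}(2), $\xi_1$ varies by $O(T^{\epsilon-2\sigma})$ on the points of $X_T$ within $\beta_T$ of $Q$. So, given $Q$ and $a_N$, the integer $a_1$ lies in an interval of length $O(T^{w_1-\sigma})$. As $w_1\ge1/N>\sigma$, there are $\lesssim T^{1-\sigma}$ vectors $\ba$ for each $Q$. By Lemma \ref{trans} they contribute $\lesssim T^{\theta-\sigma}\vol Q$, which suffices.

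\emph{Case (II).} Fix a power of two $M$ with $M/2<q\le M$. There are $O(\log T)$ choices. Define $s\ge T^{-w_1}$ by
\[
\prod_i\max(1,A_i)=M,\qquad A_i=sT^{w_i}.
\]
Then $s^NT\le M$, so $s\ll T^{-\sigma/N}$. Since $\prod(\lfloor A_i\rfloor+1)>q$, the pigeonhole principle gives $\ba\ne0$ with $|a_i|\le A_i$ and $q\mid\ba\cdot\bmm$. With $a_0=-\ba\cdot\bmm/q$ we get
\[
|L_a(x')|\le\psi:=4NsT^\epsilon/M.
\]
Here $\psi\ge T^{-2}$ and $\psi M\lesssim T^{-\gamma}$. If $A_N\ge1$, then $M=s^NT$ and
\[
A_N^{p-1}\psi=4Ns^{p-N}T^{(p-1)w_N-1+\epsilon}\lesssim T^{-\gamma}.
\]
So Corollary \ref{box} applies, and the claim is proved.

Thus $E_T$ is covered by $O(T^{-\epsilon/2}\beta_T^{-d})$ balls of radius $\beta_T$. It follows that $\dim\limsup E_T\le d-\kappa$ with $\kappa=\epsilon/(6N+2)$.

Let $x\in X\setminus\limsup E_T$. Lemma \ref{typical}(2), with $T\asymp|x'-x|^{-1/3}$, gives differentiability at $x$ and (R1). For $u=e_1$ we have $\ba\cdot v=a_1+a_N\xi_1(x)$. Choose $\tau$ with $\sigma\tau<\min(\epsilon,w_N)$, and suppose that $\Gamma_T(y,v)$ is not $T^\sigma$-good for some large $T$. A vector violating (i) gives (I). By \eqref{dual}, a vector violating (ii) has $|q|\le T^{1-\sigma}$ and $|qy_i-m_i|\ll T^{\sigma\tau-w_i}$. Here $q=0$ would force $\bmm=0$, so (II) holds. Both are excluded, which proves (R2).
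\end{proof}

\section{Application to convex bodies}

Let $\Sigma\subset K$ be the set of points having a supporting hyperplane parallel to $e_N$. The set $K\setminus\Sigma$ is covered by countably many pieces $\{(x,\pm f(x)):x\in X\}$ of the kind just studied. The sign does not affect any of our Diophantine conditions.

\begin{lemma}\label{shadow}
If $K$ is $p$-convex then $\dim\Sigma\le d-1/p$.
\end{lemma}

\begin{proof}
In any chart, the points of $\Sigma$ are those having a subgradient $\xi$ with $\xi\cdot e=b$, for a fixed non-zero $(e,b)\in\R^d\times\R$. If $e=0$ there are none. Otherwise let $\pi$ be the orthogonal projection along $e$. For two such points \eqref{pconv} gives
\[
|x-x'|^p\ll(\xi-\xi')\cdot(x-x')\ll|\pi(x-x')|.
\]
So the set is covered by $O(r^{-(d-1)}r^{1/p-1})$ cubes of side $r$.
\end{proof}

Taking $\omega=1/N$ in the next theorem gives statement 1 of the Main Theorem.

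\begin{theorem}\label{bad}
Let $0<\omega\le1/N$ and $2\le p<1+1/\omega$. There is $\kappa=\kappa(N,p,\omega)>0$ with the following property. Let $K$ be $p$-convex and let $\Phi:U\to K$ be a chart. Let
\[
\mathcal S=\bigcap_{i=1}^\infty\Lambda_i\big(\BA(w^{(i)})\big),
\]
where the $\Lambda_i$ are non-singular affine maps and $w^{(i)}_{\min}\le\omega$. Then there is $E\subset U$ with $\dim E\le d-\kappa$ such that $\Phi^{-1}(\mathcal S)\cup E$ is HAW on $U$.

Consequently $\dim(K\cap\mathcal S)=N-1$. More generally, $\dim(\Phi(Z)\cap\mathcal S)=\dim Z$ whenever $Z\subset U$ is the support of an absolutely friendly measure with a power law and $\dim Z>d-\kappa$.
\end{theorem}

\begin{proof}
We may assume $p\ge N$. Fix $i$, and consider the $p$-convex hypersurface $K'=\Lambda_i^{-1}K$ with the chart $\Phi'=\Lambda_i^{-1}\Phi$ and the weight $w^{(i)}$. Take $\kappa\le1/p$ as in Theorem \ref{exceptional}. By that theorem and Lemma \ref{shadow}, every $y\in K'$ outside a set of dimension at most $d-\kappa$ is regular in a piece $(x,\pm f(x))$.

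At such a point $K'$ has a unique supporting hyperplane. Every $y'\in K'$ is within $O(|y'-y|^{3/2})$ of it, and the vector $v$ of (R2) is parallel to it. If $y=\Phi'(x)$, this hyperplane corresponds to a supporting affine function of the convex function defining $\Phi'$. So $\Phi'$ satisfies (R1) at $x$, and $v$ lies in the image of $D\Phi'(x)$. Thus $x$ is regular for $\Phi'$.

The non-regular points of $\Phi'$ therefore lie in a Borel set $E_i$ of dimension at most $d-\kappa$. Put $E=\bigcup E_i$ and apply Theorem \ref{game} and Proposition \ref{HAW}(1). The dimension statements follow from Proposition \ref{HAW}(2), the first by taking $Z$ to be a cube.
\end{proof}

Recall that $K$ is \emph{strongly extremal} if for almost every $y\in K$ and every $\gamma>0$ the inequality
\[
|L_a(y)|\le\prod_{i=1}^N\max(1,|a_i|)^{-1-\gamma}
\]
has finitely many solutions.

\begin{theorem}\label{extremal}
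Every $(N+1)$-convex hypersurface is strongly extremal.
\end{theorem}

\begin{proof}
Fix $0<\gamma<1$. After permuting coordinates it suffices to consider solutions with $|a_1|\ge\dots\ge|a_N|$, and by Lemma \ref{shadow} we may work in a piece $(x,f(x))$. Let $A_i$ be the least power of two with $A_i\ge\max(1,|a_i|)$. Put $T=\prod A_i$ and $\psi=4^NT^{-1-\gamma}$. Since $A_N^N\le T$, Corollary \ref{box} applies with $p=N+1$. There are $O(\log^NT)$ choices of $(A_i)$ for each $T$. Now use Lemma \ref{typical}(1) and the Borel--Cantelli lemma.
\end{proof}

At regular points, Khintchine's theorem follows by linearization and the geometry of numbers, much as in \cite{BDV,BY}. We use the ubiquity lemma of \cite{BDV} in the following form. Let a family of fractions $m/q$ in an interval $I_0$ be given, and let $\varrho(T)\to0$. Suppose that there is $c>0$ such that, for each interval $J\subset I_0$ and all large $T$, the $\varrho(T)$-neighborhoods of those with $q\le T$ cover a proportion $c$ of $J$. Let $\chi$ be decreasing, with $\chi(2T)\le\chi(T)/2$ and $\sum_T\chi(T)/\varrho(T)=\infty$. Then almost every $s\in I_0$ satisfies $|s-m/q|<\chi(q)$ for infinitely many members of the family.

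\begin{theorem}\label{khin}
Let $K$ be $p$-convex with $p<1+1/w_{\min}$. Then $K\cap W(w,\varphi)$ has zero or full surface measure according as $\sum\varphi(q)$ converges or diverges.
\end{theorem}

\begin{proof}
Again assume $p\ge N$. By Lemma \ref{shadow}, Theorem \ref{exceptional} and Fubini's theorem, it suffices to treat a curve
\[
y(s)=(s,x_2,\dots,x_d,f(s,x_2,\dots,x_d)),\qquad s\in I_0,
\]
for which almost every $s$ is regular. Let $R_C$ be the set of its $C$-regular points.

Put $\eta=\eta_T=T\varphi(T)$. The series converges exactly when $\sum_T\eta_T$ does. We may assume $(\log T)^{-2}\le\eta\le1$ for large $T$. Indeed, in the convergence case we may replace $\varphi(q)$ by $\max(\varphi(q),1/(q\log^2q))$. In the divergence case we first replace it by $\min(\varphi(q),1/q)$. Taking the same maximum then adds only a null set, by the convergence case.

For $s_0\in R_C$ let $I$ be the interval of radius $R\rho_T$ about $s_0$, where $R=T^{\sigma(N+3)}$. Let $\Psi$ be the tangent affine map at $s_0$, and $v=y'(s_0)$. As in \eqref{lin}, $|y-\Psi|\ll T^{-1/8}\rho_T$ on $2I$.

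\emph{Convergence.} Suppose that $T\le q<2T$ and that $|qy_i(s)-m_i|<\varphi(q)^{w_i}$ for all $i$ and some $s\in I$. Then the vector \eqref{dual} of $\Gamma_T(y(s_0),v)^*$ lies in a box
\[
|z_0|\le2,\qquad|z_1|\ll R,\qquad|z_i|\ll\eta^{w_i}\quad(i\ge2).
\]
Since $\Gamma_T(y(s_0),v)$ is $T^\sigma$-good, for large $T$ it has no non-zero point in any fixed dilate of the polar body. By Mahler's transference theorem the box contains $N+1$ independent points of the dual lattice. Hence the number of its lattice points is bounded by a multiple of its volume, that is, by $O(R\eta^{1-w_1})$. Each accounts for a set of $s$ of length $O(\rho_T\eta^{w_1})$. Together they cover a proportion $O(\eta)$ of $I$. Cover $R_C$ by intervals $I$ with bounded overlap, and apply the Borel--Cantelli lemma.

\emph{Divergence.} For a constant $M$ put
\[
g=\diag(M,\ M^{-N}\eta^{1-w_1},\ M\eta^{-w_2},\dots,M\eta^{-w_N}).
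\]
Apply Lemma \ref{inherit}(1) to Lebesgue measure on $\R$. For large $T$ and at least half of the $s\in I$, the shortest non-zero vector of $g\Gamma_T(\Psi(s),v)^*$ has length $\gg_N1$. The covering radius of this lattice is then at most some $M_0(N)$. Take $M=4M_0$. For these $s$ there is a vector $z\in\Gamma_T(\Psi(s),v)^*$ with
\[
|z_0-\tfrac34|\le\tfrac14,\qquad|z_1|\le\tfrac14M^{N+1}\eta^{w_1-1},\qquad|z_i|\le\tfrac14\eta^{w_i}\quad(i\ge2).
\]
By \eqref{dual}, $T/2\le q\le T$ and
\[
|s-m_1/q|\le\varrho(T):=M^{N+1}\rho_T\eta^{w_1-1}.
\]
Also $r_i-r_1v_i=m_i-q\Psi_i(m_1/q)$. Hence, for large $T$,
\begin{equation}\label{res}
\|qy_i(m_1/q)\|\le\tfrac12\varphi(q)^{w_i}\qquad(i\ge2).
\end{equation}
Given an interval $J$, choose $C$ so that $R_C$ fills half of $J$. For large $T$, disjoint intervals $I\subset J$ then cover a fifth of $J$. So the fractions satisfying \eqref{res} meet the hypothesis of the ubiquity lemma with $c=1/10$. Apply it with $\chi(q)=c'\varphi(q)^{w_1}/q$, noting that $\chi(T)/\varrho(T)\asymp\eta_T$. If $c'$ is small in terms of the Lipschitz constant of $f$, it gives $y(s)\in W(w,\varphi)$ for almost every $s$.
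\end{proof}

\section{Sharpness of the threshold}

\begin{theorem}\label{sharp}
For every $p>2$ there is a centrally symmetric $p$-convex hypersurface $K\subset\R^N$ such that, for every $y\in K$ and every $\eta>0$, the inequality $|L_a(y)|<|\ba|^{1-p+\eta}$ has solutions with $|\ba|$ arbitrarily large.
\end{theorem}

By \eqref{dani}, this $K$ misses $\BA(w)$ for every weight with $1+1/w_{\min}<p$. If $p>N+1$, all its points are very well approximable. By Khintchine's transference principle they are so in the simultaneous sense too. Thus statement 3 fails for equal weights and $\varphi(q)=1/(q\log^2(2q))$, and the Main Theorem follows.

\begin{lemma}\label{oneside}
Let $y\in\R^N$ lie on no rational hyperplane, and let $\xi\in\R^N$ have $\xi_j\ne0$. There are $a\in\Z^{N+1}$ with $a_j>0$ arbitrarily large such that $\ell=(\xi_j/a_j)L_a$ satisfies
\[
|\nabla\ell-\xi|\ll a_j^{-1},\qquad0<\ell(y)\ll a_j^{-2}.
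\]
\end{lemma}

\begin{proof}
Let $m(H)$ be the least value of $|L_a(y)|$ subject to $1\le a_j\le H$ and $|a_i-a_j\xi_i/\xi_j|<1$ for $1\le i\le N$. By Minkowski's theorem, $0<m(H)\le2/H$ for $H\ge3$. So $m(H)<m(H-1)$ for infinitely many integers $H$. Let $b$ and $b'$ attain these two minima, so that $b_j=H>b'_j$. One of the vectors $a=b$, $b'$, $b-b'$ has $\xi_jL_a(y)>0$. It also has $1\le a_j\le H$, $|L_a(y)|\le2/(H-1)$ and $|a_i-a_j\xi_i/\xi_j|<2$. Since $0\ne L_a(y)\to0$, we have $a_j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Consider the symmetric open sets
\[
O_k=\{y:\ |L_a(y)|<|\ba|^{1-p+1/k}\text{ for some }a\text{ with }|\ba|\ge k\}.
\]
Each contains all rational hyperplanes. For a continuous function $G$ on $B(0,2)$, let $K_G$ be its zero set and put
\[
c(G)=\inf_{y\ne z}\frac{G(y)+G(z)-2G(\frac{y+z}2)}{|y-z|^p}.
\]
Let $G_0=|y|^2-1$. Call $G$ \emph{admissible} if it is even, $\sup|G-G_0|<1/2$, $c(G)>4^{-p}$, and $G-m|y|^2$ is convex for some $m>0$. The function $G_0$ is admissible.

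We claim that, given $k$, every admissible $G$ is a uniform limit of admissible functions whose zero sets lie in $O_k$. Fix $0<r<1/4$ with $2^{p-1}(2r)^{p-2}\le m/2$, and let $\eta>0$ be small. Let $y_0\in K_G$, and let $\xi$ be a subgradient of $G$ at $y_0$. It is non-zero because $G(0)<0$. Suppose $\ell$ is affine, with $0<\ell(y_0)\le t^2$ and $|\nabla\ell-\xi|\le t$. Put
\[
P(y)=\ell(y)+2^{p-1}|y-y_0|^p,\qquad V=\{y\in B(y_0,2r):P(y)>G(y)\}.
\]
By Clarkson's inequality $c(P)\ge1$. On $B(y_0,2r)$ we have
\[
P(y)-G(y)\le t^2+t|y-y_0|-\tfrac m2|y-y_0|^2.
\]
So for small $t$ the set $V$ is an open neighborhood of $y_0$ of diameter $O(t)$, it is contained in $B(y_0,r)$, and $P-G<\eta$ on it.

We can choose $\ell$ so that all zeros of $P$ in $V$ lie in $O_k$. If $y_0\in O_k$, take $\ell(y)=\xi\cdot(y-y_0)+t^2$ with $t$ small. Otherwise take $\ell$ from Lemma \ref{oneside}, with $t\asymp1/a_j\asymp1/|\ba|$. A zero $y\in V$ of $P$ has $|\ell(y)|\ll t^p$, that is, $|L_a(y)|\ll|\ba|^{1-p}$. It lies in $O_k$ once $|\ba|$ is large.

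Cover $K_G$ by finitely many such sets $V$, and add their reflections in the origin. Let $G'$ be the maximum of $G$ and the corresponding functions $P$, each used only on its ball $B(y_0,2r)$. Then $G'$ is even and continuous, and $G\le G'\le G+\eta$. Since $G'>G$ on $K_G$, every zero of $G'$ is a zero of some $P$ in its set $V$. Hence $K_{G'}\subset O_k$.

To estimate $c(G')$, consider a chord $[y,z]$.
\begin{itemize}
\item If $G'=G$ at its midpoint, the quotient is at least $c(G)$.
\item If $G'=P>G$ at the midpoint and $|y-z|\le2r$, then the chord lies in the ball of $P$, and the quotient is at least $1$.
\item If $|y-z|>2r$, the quotient is at least $c(G)-2\eta(2r)^{-p}$.
\end{itemize}
So $c(G')>4^{-p}$ for small $\eta$. In particular $G'$ is convex. The condition $K_{G'}\subset O_k$ is open in the uniform norm. Adding a small multiple of $|y|^2$ to $G'$ therefore proves the claim.

Apply the claim for $k=1,2,\dots$ in turn, with errors so small that the uniform limit $G$ has $K_G\subset O_k$ for every $k$. Then $c(G)\ge4^{-p}$ and $|G-G_0|\le1/2$. Thus $\Omega=\{G\le0\}$ is a symmetric convex body with boundary $K_G$, and $G$ is Lipschitz near $\Omega$. For $y,z\in\Omega$ we have $G(\frac{y+z}2)\le-\frac12\,4^{-p}|y-z|^p$. Hence $K_G$ is $p$-convex.
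\end{proof}

\end{document}
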